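\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\newcommand{\Mo}{M^{\circ}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{ex}{Example}

\begin{document}

\title{On the Schl\"afli inequality for Einstein cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\begin{center} {\bf Abstract} \end{center}

By the Schl\"afli formula, the volume decreases along a family of negative
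Einstein cone metrics whose cone angles increase. We prove a global form of
this fact, in every dimension. A negatively curved Einstein cone metric with
cone angles at most $\pi$ is the unique minimizer of the volume among all cone
metrics whose angles are no larger and whose scalar curvature is no smaller.

It follows that such a metric is determined by its cone angles. This extends
Kojima's global rigidity theorem from hyperbolic cone-manifolds of dimension 3
to Einstein cone-manifolds of any dimension. We also obtain the uniqueness of
Einstein cone metrics on real and complex hyperbolic cone-manifolds of dimension
4, and a sharp bound on the volume of representations with elliptic meridians.

\begin{center} {\bf R\'esum\'e} \end{center}

On d\'emontre une forme globale de la formule de Schl\"afli : une m\'etrique
d'Einstein conique \`a courbure n\'egative, d'angles au plus $\pi$, est l'unique
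minimum du volume parmi les m\'etriques coniques dont les angles ne sont pas
plus grands et dont la courbure scalaire n'est pas plus petite. Elle est donc
d\'etermin\'ee par ses angles, en toute dimension.
\end{quote}

\bigskip

Let $M$ be a closed, connected, oriented manifold of dimension $n\geq 3$, and
let $\Sigma\subset M$ be a closed oriented submanifold of codimension 2, with
components $\Sigma_i$. Consider a smooth family of metrics $g_t$ with
$\ric=-(n-1)g_t$, having a cone singularity of angle $\alpha_{i,t}$ along
$\Sigma_i$. Rivin and Schlenker \cite[Corollary 1]{RS} showed that
\begin{equation} \label{schlafli}
(n-1)\,\frac{d}{dt}\vol(M,g_t) = -\sum_i \vol(\Sigma_i,g_t)\,
\frac{d\alpha_{i,t}}{dt}~.
\end{equation}
They presented their results as a sign that part of 3-dimensional hyperbolic
geometry should survive for negatively curved Einstein manifolds.

Formula (\ref{schlafli}) compares two metrics only if they are joined by a path
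of Einstein metrics. Such paths are hard to construct in dimension 3, and no
general construction is known in higher dimension. Our purpose is to do without
them. Cone metrics are defined in Section 1; we call one {\em negatively curved}
if its sectional curvature is bounded above by a negative constant outside
$\Sigma$.

\begin{thm} \label{main}
Let $h$ be a negatively curved cone metric on $(M,\Sigma)$, with
$\ric=-(n-1)h$ and with cone angles $\beta_i$. Let $g$ be any cone metric on
$(M,\Sigma)$ with cone angles $\alpha_i\leq\min(\beta_i,\pi)$. Call $S$ the
scalar curvature of $g$, and $S_-=\max(-S,0)$. Then
\begin{equation} \label{ineq}
\int_M \left(\frac{S_-}{n(n-1)}\right)^{n/2} dV_g \;\geq\; \vol(M,h)~.
\end{equation}
In particular, $S\geq -n(n-1)$ implies $\vol(M,g)\geq\vol(M,h)$.
\end{thm}

\begin{thm} \label{equal}
In the same setting, if $S\geq -n(n-1)$ and $\vol(M,g)=\vol(M,h)$, then $(M,g)$
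and $(M,h)$ are isometric.
\end{thm}

The main consequence is Theorem \ref{rigid}: {\em a negatively curved Einstein
cone metric with angles at most $\pi$ is determined, up to scale and isometry,
by its cone angles.} In dimension 3 this is due to Kojima \cite{Ko}, and Weiss
\cite{We} extended it to singular graphs. Their proofs decrease the angles until
Mostow's theorem applies. They rely on local rigidity \cite{HK1} and on a study
of degenerations which is special to dimension 3. In higher dimension, the
closest result we know is infinitesimal: Montcouquiol \cite{Mo} proved that
hyperbolic cone-manifolds with angles less than $2\pi$ have no first-order
Einstein deformation preserving the angles. For general angles the holonomy is
neither discrete nor faithful, so the entropy method of \cite{BCG} does not
apply.

The set $\Sigma$ may be empty. For hyperbolic $h$, Theorem \ref{main} is then
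the statement conjectured by Schoen \cite{Sc}. It follows in dimension 3 from
Perelman's work (see \cite{AST}), and under a bound on the Ricci curvature from
\cite{BCG}. A bound in terms of the simplicial volume, with a dimensional
constant, is given in \cite{OAI}, and a version with boundary is discussed in
\cite{Mc}. We use none of these results. The singular case does not reduce to
the smooth one, since an angle less than $2\pi$ is a concentration of positive
curvature, and $M$ may well be a sphere.

The proof produces maps from $(M,g)$ to $(M,h)$ whose Jacobian is controlled by
$S$. They minimize a regularization of the integral of the trace norm of the
differential. For surfaces, this functional and its convexity appear in
\cite{TV} and \cite{BMS}. Section 1 sets up the space of maps. Section 2 shows
how to smooth a map near $\Sigma$, and is the place where the hypothesis on the
angles is used. In Section 3 we make the minimizers Lipschitz, by means of a
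weight which barely lowers the scalar curvature. Section 4 contains the bound on
the Jacobian, a real counterpart of Chern's volume-decreasing lemma \cite{Ch}.
Section 5 treats the case of equality, and Section 6 the applications. We do not
reach angles between $\pi$ and $2\pi$, for which global rigidity is expected in
dimension 3; Section 6 explains the obstacle.

\medskip

We write $\Mo=M\setminus\Sigma$ and $N=(M,h)$. Integrals over $M$ refer to $g$,
covariant derivatives are denoted by $D$, and $\Delta=\dv\nabla$. The flat
2-dimensional cone of angle $\alpha$ is $C_\alpha$. A linear map $A$ between
$n$-dimensional Euclidean spaces has singular values
$\sigma_1\geq\dots\geq\sigma_n\geq 0$, and we set $|A|^2=\sum\sigma_i^2$ and
$\|A\|=\sum\sigma_i$. If $Ae_i=\sigma_i e'_i$ with $(e_i)$ and $(e'_i)$
orthonormal, $K_{ij}$ is the sectional curvature of the target on the plane
spanned by $e'_i$ and $e'_j$.

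\section{Cone metrics and equivariant maps}

A {\em cone metric} is a smooth metric on $\Mo$ which, in some tubular
neighborhood of each component of $\Sigma$, has the form
\begin{equation} \label{cone}
dr^2+a^2r^2(1+\kappa r^2)\,\eta^2+\gamma+r^2 b+e~,
\qquad |D^m e|=o(r^{2-m})\quad (m=0,1,2)~.
\end{equation}
Here $r$ is the radius, $\eta$ is a connection form of period $2\pi$ on the
normal circle bundle, and $2\pi a>0$ is the cone angle. The metric $\gamma$, the
function $\kappa$ and the symmetric 2-tensor $b$ are smooth on $\Sigma$. In
other words, the metric is rotationally symmetric up to second order. Real and
complex hyperbolic cone-manifolds with smooth singular locus are of this form.
A cone metric is bi-Lipschitz to a smooth metric.

In (\ref{cone}), drop $e$ and replace $ar$ by a function $f(r)$ such that $f'$
and $f/r$ stay between positive constants. Let $\nu$ be the unit vector tangent
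to the circles, let $q=rf'/f$, and let $x,y$ be horizontal vectors tangent to
$\Sigma$. The formulas for a Riemannian submersion with Killing fibers give the
curvature tensor up to $O(r)$. On $T\Sigma$ it is that of $\gamma$, and
\begin{equation} \label{curv}
\begin{gathered}
\langle \Rm(x,\partial_r)\partial_r,y\rangle=-b(x,y)~,\qquad
\langle \Rm(x,\nu)\nu,y\rangle=-q\,b(x,y)~,\\
K(\partial_r,\nu)=-f''/f-(1+2q)\kappa~.
\end{gathered}
\end{equation}
The components containing $\partial_r$ once and $\nu$ once form a tensor
$f'\Rm_1$, where $\Rm_1$ depends only on $d\eta$. The other components vanish.
Taking $f=ar$, we see that cone metrics have bounded curvature.

From now on $g$ and $h$ are as in Theorem \ref{main}. Fix an integer $k\geq 2$
with $k\beta_i\geq 2\pi$ for all $i$, and give $M$ the orbifold structure of
order $k$ along $\Sigma$. The next lemma adapts the smoothing of Gromov and
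Thurston \cite{GT}.

\begin{lemma} \label{smooth}
There are $c>0$ and smooth orbifold metrics $h_j$ with sectional curvature at
most $-c$, such that $h_j=h$ outside tubes whose radii tend to $0$. Inside those
tubes, $h_j=(1+o(1))(dr^2+f_j^2\eta^2+\gamma)$, with $r/k\leq f_j\leq ar$.
\end{lemma}

\pf
Let $f=f_j$ be smooth and convex, with $f=r/k$ near $0$ and $f'=a$ for
$r\geq j^{-4}$. The associated metric is smooth on the orbifold, and $q\geq 1$,
$0<f'\leq a$. Suppose that the curvature of $h$ is at most $-2c$, and write its
limit along $\Sigma$ as $\Rm_0+a\Rm_1$. By (\ref{curv}), $b>0$ and $\kappa>0$.
The reflection $\nu\mapsto-\nu$ changes this limit into $\Rm_0-a\Rm_1$. Hence
the convex combination $\Rm_0+f'\Rm_1$ has sectional curvature at most $-2c$.
The remaining terms in (\ref{curv}), which contain $f''$ or $q-1$, can only
decrease it.

For $1/(2j)\leq r\leq 1/j$ we have $f=ar+O(j^{-4})$ and $f'=a$. The new metric
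therefore differs there from $h$ by a tensor whose derivatives of order
$m\leq 2$ are $o(j^{m-2})$. Interpolating with a cutoff function changes the
curvature by $o(1)$. It remains to discard the small values of $j$.
\epf

The universal orbifold cover $X$ is thus a Hadamard manifold for each $h_j$
\cite[III.${\cal G}$.2.15]{BH}. The group $\pi_1(\Mo)$ acts on $X$ through a
discrete cocompact group, and fixes no point at infinity. The components of the
preimage of $\Sigma$ will be called {\em axes}. The fixed set of a meridian is
an axis.

By a {\em map} we mean an equivariant map $F$ from the universal cover of $\Mo$
to $X$. We also write $F$ for the induced map to $N$, and we set
$$ \Omega(F)=\{x\in\Mo~|~F(x)\notin\Sigma\}~. $$
Outside $\Omega(F)$, the differential of a Sobolev map is almost everywhere
tangent to an axis. Its singular values for $h$ are therefore defined almost
everywhere. If $\psi\geq 0$ is even and convex, $\Psi(A)=\sum\psi(\sigma_i)$ is
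a convex function of $A$. We write $\Psi_j$ when $h_j$ is used in place of $h$.

\begin{lemma} \label{lsc}
For a fixed Sobolev map, $\Psi_j(dF)\to\Psi(dF)$ almost everywhere. If
$F_j\to F$ locally uniformly and weakly in $W^{1,2}_{loc}(\Mo)$, then for every
measurable $v\geq 0$,
$$ \int v\,\Psi(dF)\leq\liminf\int v\,\Psi_j(dF_j)~. $$
The same holds with $\Psi$ in place of $\Psi_j$.
\end{lemma}

\pf
The first assertion is clear. On a compact subset of $\Omega(F)$, we have
$h_j=h$ along $F_j$ for large $j$, and the second assertion is the classical
semicontinuity of convex integrals. On a compact subset of
$\Mo\setminus\Omega(F)$, compose with the projection $\Pi$ of a tube on its
axis. Along $F_j$, its differential has operator norm at most $1+o(1)$, and
$d(\Pi\circ F)=dF$ almost everywhere on this set. So the classical result
applies to $\Pi\circ F_j$.
\epf

Applied to curves, the same argument shows that the distances $d_j$ of $h_j$
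converge to the distance $d$ of $h$. Hence $(X,d)$ is CAT(0). At a point of an
axis over $\Sigma_i$, its tangent cone is $\R^{n-2}\times C_{k\beta_i}$, and the
meridian acts by a rotation of angle $\beta_i$.

Let $p=n+1$, and let $\cF$ be the space of maps with $dF\in L^p(M)$. It contains
the lift of the identity of $M$, which is Lipschitz. By Morrey's inequality, its
elements are H\"older continuous up to $\Sigma$. Since no point at infinity is
fixed, the points of $X$ moved a bounded distance by a finite set of generators
form a bounded set. So a sequence in $\cF$ with differentials bounded in $L^p$
has a uniformly convergent subsequence. Any two elements of $\cF$ are
geodesically homotopic, so they all induce maps $M\to N$ of degree one. For a
Lipschitz map $F$ with Jacobian $J$, this gives
\begin{equation} \label{degree}
\int_M (\xi\circ F)\,J=\int_N\xi\,dV_h\qquad\mbox{for all } \xi\in C^0(N)~.
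\end{equation}

\section{Smoothing maps near the singular locus}

We begin with a sharp Poincar\'e inequality. Fix a component of $\Sigma$, with
angles $\alpha\leq\min(\beta,\pi)$, and a meridian $\mu$ of it. Let $\Sp$ be the
unit sphere of $\R^{n-2}\times C_\alpha$, and let $(r,\theta)$, with
$\theta\in\R/\alpha\Z$, be polar coordinates on $C_\alpha$.

\begin{lemma} \label{poincare}
Let $G$ be a bounded map of finite energy from the universal cover of
$\Sp\setminus\{r=0\}$ to $X$, with $G(\theta+\alpha)=\mu\, G(\theta)$. There is
a point $o$ on the axis of $\mu$ such that
$$ (n-1)\int_{\Sp} d(G,o)^2\leq\int_{\Sp}|dG|^2~. $$
\end{lemma}

\pf
On $\Sp$ we have $-\Delta r+r^{-1}=(n-1)r$. Writing a function $v$ as a multiple
of $r$ and integrating by parts gives
\begin{equation} \label{ground}
\int_{\Sp}|d'v|^2+\frac{v^2}{r^2}\geq (n-1)\int_{\Sp}v^2~,
\end{equation}
where $d'$ is the derivative in the directions orthogonal to $\partial_\theta$.

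Let $o$ minimize $\int d(G,o)^2$ on the axis. As $X$ is CAT(0), the map
$\log_o:X\to\R^{n-2}\times C_{k\beta}$ is 1-Lipschitz. It preserves the distance
to $o$ and commutes with $\mu$. Write $\log_oG=(V,W)$. It is enough to prove the
inequality for $V$ and for $W$.

The function $V$ is defined on $\Sp$, and $\int V=0$ by the first variation
formula. Its average in $\theta$ can be seen as a function with zero mean on the
round sphere $S^{n-1}$, whose first eigenvalue is $n-1$. Its other Fourier modes
have frequency at least $2\pi/\alpha\geq 1$, so (\ref{ground}) applies to them.

For $W$, by (\ref{ground}) with $v=|W|$, it suffices to show on almost every
circle that
\begin{equation} \label{wirt}
\int_0^\alpha|\partial_\theta W|^2d\theta\geq\int_0^\alpha|W|^2d\theta~.
\end{equation}
If $W$ goes through the apex, $|W|$ is $\alpha$-periodic and has a zero. Then
(\ref{wirt}) is Wirtinger's inequality, since $\alpha\leq\pi$. Otherwise the
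polar angle $\vartheta$ of $W$ varies over a period by some
$\Theta\equiv\pm\beta$ modulo $k\beta$, and $|\Theta|\geq\beta\geq\alpha$. The
plane curve $|W|e^{i\alpha\vartheta/\Theta}$ is then no faster than $W$. It is
multiplied by $e^{i\alpha}$ over a period, so its frequencies lie in
$1+(2\pi/\alpha)\Z$. They all have modulus at least $1$, again because
$\alpha\leq\pi$.
\epf

We now define the integrand. Fix smooth even functions $\phi_1,\phi_2$ vanishing
at $0$, as follows: $\phi_1''>0$ and $\phi_1'(t)=1-1/t$ for $t\geq 2$; $\phi_2$
is convex, vanishes on $[-1,1]$, and $\phi_2'(t)=t^{p-1}$ for large $t$. For
$0<\epsilon\leq 1\leq\Lambda$, set
$$ \phi(t)=\epsilon\,\phi_1(t/\epsilon)+\Lambda\,\phi_2(t/\Lambda)~,\qquad
\Phi(A)=\sum_i\phi(\sigma_i)~,\qquad
B(A)=\phi'(\sigma_2)\,\sigma_2\,\sigma_1^2~. $$
The function $\Phi$ is smooth, with positive definite Hessian. Its gradient $P$
at $A$ is given by $Pe_i=\phi'(\sigma_i)e'_i$. We have $\phi(t)\leq t$ on
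$[0,\Lambda]$, and
\begin{equation} \label{phi}
\phi'(t)=1-\frac{\epsilon}{t}\ \mbox{ on } [2\epsilon,\Lambda]~,\qquad
\frac t2-\epsilon\leq\phi(t)\leq t\phi'(t)\leq C(1+\phi(t))\ \mbox{ for }
t\geq 0~,
\end{equation}
with $C$ independent of $\epsilon$ and $\Lambda$.

A {\em regular weight} is a bounded function $w\geq 1$ in $W^{1,2}(M)$, smooth
on $\Mo$, such that $\Delta w$ is bounded and $\Delta w\leq w$. We set
$E_w(F)=\int w\,\Phi(dF)$.

\begin{prop} \label{resolvent}
There is a constant $C_0$, independent of $\epsilon$ and $\Lambda$, with the
following property. For $F\in\cF$ and $0<t<1/(C_0+1)$, there is a Lipschitz map
$G_t\in\cF$ such that, for every regular weight $w$,
\begin{equation} \label{res}
\int_M\big((1-C_0t)w-t\Delta w\big)\Phi(dG_t)+ct\int_{\Omega(G_t)}B(dG_t)
\leq E_w(F)+C_0t\int_M w~.
\end{equation}
As $t\to 0$, $G_t\to F$ uniformly and weakly in $W^{1,p}$, and $dG_t\to dF$ in
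measure on $\Omega(F)$.
\end{prop}

\pf
Except for $C_0$, the constants in this proof may depend on $F$ and $t$. They do
not depend on $j$.

\smallskip
{\em The smooth targets.} Let $G^j$ minimize
\begin{equation} \label{functional}
\int_M |dG|^2+t^{-1}d(G,F)^2
\end{equation}
for the metric $h_j$. The minimizer exists because the energy is convex and
semicontinuous, and the second term is uniformly convex \cite{KS}. Contracting
towards a point $o$ shows that $v=d_j(G^j,o)$ locally satisfies
$\Delta v\geq -C(1+v)$. This also holds across $\Sigma$ when $o$ is on the
corresponding axis. By Moser's estimate, $d_j(G^j,F)\leq C$. The target is a
Hadamard manifold, so $G^j$ has no singular point in $\Mo$ \cite{SU}. Its
tension field is $-t^{-1}\log_{G^j}F$, and hence $G^j\in W^{3,p}_{loc}(\Mo)$.

Let $A_s$, $s\in[0,1]$, be the differential along the geodesic homotopy from
$G^j$ to $F$, and let $Z$ be the velocity of the homotopy. By the Jacobi
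equation,
\begin{equation} \label{convex}
\frac{d^2}{ds^2}\Phi_j(A_s)=D^2\Phi_j(A_s',A_s')
-\sum_i\phi'(\sigma_i)\sigma_i\langle\Rm(e'_i,Z)Z,e'_i\rangle\geq 0~.
\end{equation}
Thus $\langle P,D\log_{G^j}F\rangle\leq\Phi_j(dF)-\Phi_j(dG^j)$, where $P$ is
taken at $A=dG^j$. The Bochner formula and the convexity of $\Phi$ give
$$ \Delta\Phi_j(A)\geq -t^{-1}\langle P,D\log_{G^j}F\rangle
+\langle P,A\circ\ric_g\rangle
-\sum_{i\neq l}K_{il}\,\phi'(\sigma_i)\sigma_i\sigma_l^2~. $$
Since $\ric_g$ is bounded, (\ref{phi}) yields
\begin{equation} \label{bochner}
t\,\Delta\Phi_j(dG^j)\geq(1-C_0t)\Phi_j(dG^j)-\Phi_j(dF)-C_0t+ct\,B(dG^j)~.
\end{equation}
The same computation for $|A|^2$ gives
$\Delta|dG^j|^2\geq -C(|dG^j|^2+|dF|^2)$. As $p>n$, Moser's estimate shows that
the $G^j$ are locally uniformly Lipschitz on $\Mo$. More precisely, if $x$ is at
a small distance $r$ from $\Sigma$ and $z\in\Sigma$ is a nearest point, then
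\begin{equation} \label{moser}
|dG^j|^2(x)\leq C+Cr^{-n}\int_{B(z,2r)}|dG^j|^2~.
\end{equation}

A subsequence of $G^j$ converges locally uniformly on $\Mo$ to a map $G=G_t$. By
Lemma \ref{lsc}, $G$ minimizes (\ref{functional}) for $h$, and the total
energies converge. Applying the lemma to a measurable set and to its complement,
we see that the energies converge on every such set.

\smallskip
{\em The Lipschitz bound.} We use a monotonicity argument in the spirit of
\cite{GS}. Near $z\in\Sigma$, choose coordinates centered at $z$ in which $g$
differs by $O(\rho)$ from the flat metric of $\R^{n-2}\times C_\alpha$, with
bounded radial derivative; here $\rho$ is the flat distance to $z$. Let
$I(\rho)$ be the flat energy of $G$ on the ball $B_\rho$. Split $I'=I_T+I_N$
into its tangential and radial parts, and set
${\cal E}=\rho(\rho^n+I+\rho I')$.

Apply Lemma \ref{poincare} on $\partial B_\rho$. Define $\hat G$ on $B_\rho$ by
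sending each radius $[z,x]$ linearly to the geodesic $[o,G(x)]$. This map is
equivariant. As $X$ is CAT(0), its flat energy is at most
$$ \frac{\rho}{n}\left(I_T+\rho^{-2}\int_{\partial B_\rho}d(G,o)^2\right)
\leq\frac{\rho I_T}{n-1}~. $$
Replacing $G$ by $\hat G$ changes the second term of (\ref{functional}) by at
most $C\int_{B_\rho}d(G,\hat G)$. This is $O({\cal E})$ by the Poincar\'e
inequality, since $G=\hat G$ on $\partial B_\rho$. Hence
$$ (n-1)I\leq\rho I_T+O({\cal E})~. $$
Next, compose $G$ with the diffeomorphisms $x\mapsto(1+s\xi(|x|))x$, let
$s\to 0$ with both signs, and let $\xi$ tend to the indicator function of
$[0,\rho]$. This gives, for almost every $\rho$, the usual identity
$$ \rho(I_T-I_N)=(n-2)I+O({\cal E})~. $$
The two relations imply $\rho I'\geq nI-C{\cal E}$. So, for a larger $C$, the
function $e^{C\rho}(1+\rho^{-n}I)$ is nondecreasing for small $\rho$. Therefore
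$I(\rho)\leq C\rho^n$, uniformly in $z$.

Let $v$ be a weak limit of $\Phi_j(dG^j)$ on $\Mo$. By (\ref{moser}) and the
convergence of the energies, $v$ is bounded on $\Mo$. By Lemma \ref{lsc},
$v\geq\Phi(dG)$. In particular $G$ is Lipschitz.

\smallskip
{\em Integration.} On $\Omega(G)$ the convergence of $G^j$ is locally $C^1$.
So (\ref{bochner}) gives, in the sense of distributions on $\Mo$,
$$ t\Delta v\geq(1-C_0t)v-\Phi(dF)-C_0t+ct\,B(dG)\,{\bf 1}_{\Omega(G)}~. $$
Since $\Delta\log r$ is bounded, there are cutoff functions $\xi$, depending on
$\log r$ and vanishing near $\Sigma$, with $\xi\to 1$ and
$\int|\Delta\xi|+|d\xi|^2\to 0$. Test the inequality against $\xi w$. The error
terms tend to $0$, because $v$ and $w$ are bounded and $dw\in L^2$. The
coefficient $(1-C_0t)w-t\Delta w$ of $v$ is nonnegative, so we may replace $v$
by $\Phi(dG)$. This proves (\ref{res}).

Taking $w=1$ shows that $G_t$ is bounded in $W^{1,p}$ as $t\to 0$. Comparing
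with $F$ in (\ref{functional}) shows that $G_t\to F$ in $L^2$, hence uniformly,
and that $\int|dG_t|^2\leq\int|dF|^2$. By Lemma \ref{lsc} the energies converge
on every measurable set, so $dG_t\to dF$ in $L^2_{loc}(\Omega(F))$.
\epf

\section{The choice of a weight}

Minimizers of $\int\|dF\|$ can jump along hypersurfaces, and their degree can
concentrate at points. In this section we prevent both phenomena with a weight.
The essential point is that the Lipschitz bound does not depend on $\epsilon$.

\begin{prop} \label{weight}
For every $\delta\in(0,1)$ there is $\Lambda\geq 1/\delta$ such that, for every
$\epsilon\in(0,1]$, one can find a function $w\geq 1$ and a $\Lambda$-Lipschitz
map $F\in\cF$ with the following properties.
\begin{enumerate}
\item $\int(w-1)=\delta$. The function $u=\log w$ is in $W^{1,2}(M)$, with
$\int|du|^2\leq 1$, and weakly on $\Mo$
\begin{equation} \label{super}
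\Delta u+|du|^2\leq 1-1/w~.
\end{equation}
\item $F$ minimizes $E_w$ among Lipschitz maps.
\item On $\Omega(F)$, $F$ is in $W^{2,2}_{loc}$ and $\dv P=-P(\nabla u)$.
\item $\int_{\Omega(F)}B(dF)$ is bounded independently of $\delta$ and
$\epsilon$.
\end{enumerate}
\end{prop}

\pf
We take $\Lambda$ larger than the Lipschitz constant of the identity
$(M,g)\to N$. Then $\inf E_w\leq C\int w$, with $C$ independent of $\epsilon$
and $\Lambda$.

Choose smooth probability densities $m_1,m_2,\dots$ with compact support in
$\Mo$, such that an integrable function $v$ with $\int m_iv\leq L$ for all $i$
satisfies $v\leq L$ almost everywhere. Let $v_i\in W^{1,2}(M)$ solve
$v_i-\Delta v_i=m_i$. It is bounded and nonnegative, and $\int v_i=1$. Fix $l$.
For $\lambda$ in the simplex $\{\lambda\in\R_+^l~|~\sum\lambda_i=\delta\}$, set
$$ w_\lambda=1+\sum_{i\leq l}\lambda_iv_i~,\qquad\mbox{so that}\qquad
\Delta w_\lambda=w_\lambda-1-\sum_{i\leq l}\lambda_im_i~. $$
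These are regular weights.

For the target $h_j$, the functional $E_{w_\lambda}$ has a minimizer in $\cF$.
If there are two, equality holds in (\ref{convex}) along the homotopy between
them, so $A_s'=0$. The numbers $a_i(\lambda)=\int m_i\Phi_j(dF)$ therefore do
not depend on the minimizer $F$. They are continuous in $\lambda$. Indeed, when
the parameters converge, minimizers subconverge to a minimizer and the minimal
values converge; one then applies semicontinuity to the two weights $sm_i$ and
$w_\lambda-sm_i$, with $s>0$ small.

By Brouwer's theorem, some $\lambda$ is the nearest point of the simplex to
$\lambda+a(\lambda)$. This means that $\delta\max_ia_i=\sum\lambda_ia_i$. Now
let $j\to\infty$. By Lemma \ref{lsc} and the argument just used for continuity,
we obtain a weight $w_l=w_\lambda$ and a minimizer $F_l$ of $E_{w_l}$ for the
target $h$, such that
$$ \delta\max_{i\leq l}\int m_i\Phi(dF_l)=\sum_i\lambda_i\int m_i\Phi(dF_l)~. $$
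Apply Proposition \ref{resolvent} to $F_l$. By (\ref{res}), $E_{w_l}(G_t)$ is
bounded for small $t$ by a constant depending only on $g$ and $h$. Since
$E_{w_l}(F_l)\leq E_{w_l}(G_t)$, the same inequality gives
\begin{equation} \label{apriori}
\sum_i\lambda_i\int m_i\Phi(dG_t)+c\int_{\Omega(G_t)}B(dG_t)
\leq (C_0+1)E_{w_l}(G_t)+C_0\int w_l\leq C_1~,
\end{equation}
where $C_1$ is independent of $l,\delta,\epsilon$ and $\Lambda$. Letting
$t\to 0$, we find $\int m_i\Phi(dF_l)\leq C_1/\delta$ for $i\leq l$.

Let $l\to\infty$. Since $w_l-\Delta w_l$ is bounded in $L^1$, the $w_l$ are
bounded in $W^{1,q}$ for $q<n/(n-1)$ \cite{St}. Along a subsequence, $w_l\to w$
in $L^1$ and almost everywhere, and $F_l\to F$ uniformly and weakly in
$W^{1,p}$. By Lemma \ref{lsc}, $\Phi(dF)\leq C_1/\delta$. So, by (\ref{phi}),
$F$ is $\Lambda$-Lipschitz as soon as $\Lambda\geq 2C_1/\delta+2$. This fixes
the choice of $\Lambda$.

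Each $w_l$ satisfies (\ref{super}), and testing its equation against $1/w_l$
gives $\int|d\log w_l|^2\leq\delta$. Assertion 1 follows by weak
semicontinuity. For a Lipschitz map $G$,
$$ E_w(F)\leq\liminf E_{w_l}(F_l)\leq\lim E_{w_l}(G)=E_w(G)~, $$
which is assertion 2. For assertion 4, write (\ref{res}) for $F$ and $w_l$, use
$\Delta w_l\leq w_l$, and let $l\to\infty$. By assertion 2, we get a bound on
$\int_{\Omega(G_t)}B(dG_t)$ as in (\ref{apriori}). Fatou's lemma then applies as
$t\to 0$.

On $\Omega(F)$, assertion 2 gives $\dv(wP)=0$ weakly. Since $\Delta w\leq w$,
the averages of $w$ on small balls centered at $x$ are locally at most $Cw(x)$.
Mollification is therefore bounded, and converges, in $L^1_{loc}(w\,dV)$. As
$w|d(1/w)|=|du|$ is integrable, we may multiply the test fields by $1/w$. This
gives $\dv P=-P(\nabla u)$, and the right-hand side is in $L^2$. Finally, $F$ is
Lipschitz and $D^2\Phi>0$, so difference quotients show that
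$F\in W^{2,2}_{loc}(\Omega(F))$.
\epf

\section{A bound on the Jacobian}

Where the Jacobian $J$ of a map $F$ is positive, write $dF=RT$, with $R$ an
isometry and $T$ symmetric positive definite. Set
$$ Y=R^{-1}\dv R~,\qquad \cK=-\sum_{i\neq j}K_{ij}\sigma_i\sigma_j~. $$
The Einstein equation reads $\sum_{j\neq i}K_{ij}=-(n-1)$. With
$t_{ij}=\sigma_i\sigma_jJ^{-2/n}$, it implies $\sum K_{ij}\log t_{ij}=0$, so
\begin{equation} \label{amgm}
\cK-n(n-1)J^{2/n}=J^{2/n}\sum_{i\neq j}|K_{ij}|\,(t_{ij}-1-\log t_{ij})\geq 0~.
\end{equation}

The scalar curvature enters through the next lemma. Its proof begins with the
expression of $S$ in an orthonormal frame, as in Nester's work \cite{Ne}. The
point is that the quadratic term has a sign when the frame comes from a polar
decomposition.

\begin{lemma} \label{frame}
Let $F$ be Lipschitz and in $W^{2,2}_{loc}(\Omega(F))$. Let $\chi\geq 0$ be a
bounded $W^{1,2}$ function with compact support in $\Omega(F)$, vanishing where
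$J$ is below some positive constant. Then
$$ \int\chi\,(S+\cK)\leq\int 2\,d\chi(Y)+\chi|Y|^2~. $$
\end{lemma}

\pf
Suppose first that $F$ is smooth. Write $R_i=Re_i$ and
$R_{i;j}=(D_{e_j}R)e_i$, and consider the vector field
$$ Z=\sum_{i,j}\big(\langle R_j,R_{i;j}\rangle
-\langle R_i,R_{j;j}\rangle\big)e_i~. $$
The Ricci identity gives
\begin{equation} \label{div}
\dv Z=Q-|\dv R|^2+S+\cK~,\qquad Q=\sum_{i,j}\langle R_{j;i},R_{i;j}\rangle~.
\end{equation}
Since $R$ is an isometry, $Z=-2Y$ and $|\dv R|=|Y|$. It remains to see that
$Q\geq 0$.

Choose $(e_i)$ diagonalizing $T$ at the point considered, and let
$\omega_{ijl}=\langle R_{j;i},R_l\rangle=-\omega_{ilj}$. Then
$Q=\sum\omega_{ijl}\omega_{jil}$. The terms with $i=j$ are squares, and those
with $l\in\{i,j\}$ vanish. A set of three distinct indices, say $\{1,2,3\}$,
contributes $-2(xy+yz+zx)$, where $x=\omega_{123}$, $y=\omega_{231}$ and
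$z=\omega_{312}$. Now
$$ \langle (D_{e_i}dF)e_j,R_l\rangle
=\sigma_j\omega_{ijl}+\langle(D_{e_i}T)e_j,e_l\rangle~. $$
The left-hand side is symmetric in $i,j$, and the last term is symmetric in
$j,l$. Alternating over the three indices gives
$$ \sigma_1(y+z)+\sigma_2(z+x)+\sigma_3(x+y)=0~. $$
If $xy+yz+zx>0$, then $(x+y)(x+z)>0$ and $(x+y)(y+z)>0$. The three sums would
then be nonzero and of the same sign, which is impossible. So $Q\geq 0$.

In general, multiply $R$ by a cutoff function of $J$, so as to obtain a smooth
function of $dF$ which equals $R$ where $\chi\neq 0$. The Ricci identity for
this field, integrated against $\chi$, contains only derivatives of $F$ of order
at most 2, and is quadratic in the second derivatives. It therefore extends to
$F$ by mollification in charts. The other steps hold almost everywhere.
\epf

\begin{prop} \label{jacobian}
Fix $\delta$, a smooth positive function $\tau$ on $\Mo$, and smooth functions
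$\zeta_1,\zeta_2:M\to[0,1]$ with support in $\Mo$. Let $w$ and $F$ be given by
Proposition \ref{weight}, and let $\zeta=\zeta_1\cdot(\zeta_2\circ F)$. There is
a constant $C'$ such that, for all small $\epsilon$,
\begin{equation} \label{jac}
\int\zeta^2(J-\tau)_+\big(S+\cK-2(1-1/w)\big)\leq C'\epsilon~.
\end{equation}
\end{prop}

\pf
Constants here may depend on everything but $\epsilon$. Let $v=(J-\tau)_+$ and
$\chi=\zeta^2v$. Where $\chi>0$, we have $\sigma_1\leq\Lambda$ and
$\sigma_n\geq\tau\Lambda^{1-n}$. For small $\epsilon$, (\ref{phi}) then gives
$P=R-\epsilon RT^{-1}$. The cofactor $JRT^{-1}$ of $dF$ is divergence-free, so
$\dv(RT^{-1})=-RT^{-1}\nabla\log J$. The equation $\dv P=-P(\nabla u)$ becomes
\begin{align*}
Y&=-\nabla u+\epsilon T^{-1}(\nabla u-\nabla\log J)\\
&=-\nabla u-\epsilon J^{-1}T^{-1}\nabla v+O(\epsilon)(1+|du|)~.
\end{align*}
Since $d\chi=\zeta^2dv+2\zeta v\,d\zeta$, there is $c'>0$ such that
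\begin{align*}
2\,d\chi(Y)+\chi|Y|^2\leq{}&-2\langle d\chi,du\rangle+2\chi|du|^2
-(c'\epsilon-C\epsilon^2)\,\zeta^2|dv|^2\\
&+C\epsilon\,\zeta|dv|(1+|du|)+C\epsilon(1+|du|^2)~.
\end{align*}
For small $\epsilon$, the last three terms add up to at most
$C\epsilon(1+|du|^2)$. By (\ref{super}), the integral of the first two is at
most $2\int\chi(1-1/w)$. The result follows from Lemma \ref{frame}.
\epf

The weight thus acts through $S-2\Delta u-|du|^2$, which is Perelman's weighted
scalar curvature \cite{Pe}.

\medskip

\noindent{\bf Proof of Theorem \ref{main}: }
Let $s=(S_-/n(n-1))^{n/2}$, a bounded continuous function on $\Mo$. Given
$\eta\in(0,1)$, choose $\tau$ smooth with $s+\eta\leq\tau\leq s+2\eta$. Where
$J>\tau$, (\ref{amgm}) gives
$$ S+\cK\geq n(n-1)(J^{2/n}-s^{2/n})\geq c_\eta $$
for some $c_\eta\in(0,1]$. The middle term is at least $3$ when $J\geq C_2$,
where $C_2$ depends only on $g$. Since $0\leq 1-1/w\leq\min(1,w-1)$, it follows
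from (\ref{jac}) that
\begin{equation} \label{excess}
c_\eta\int\zeta^2(J-\tau)_+\leq 2C_2\delta+C'\epsilon~.
\end{equation}
By (\ref{degree}),
$$ \int_N\zeta_2^2\,dV_h=\int_M(\zeta_2\circ F)^2J
\leq\int_M(s+2\eta)+\frac{2C_2\delta+C'\epsilon}{c_\eta}
+\Lambda^n\int_M(1-\zeta_1^2)~. $$
Let $\epsilon\to 0$, then $\zeta_1,\zeta_2\to 1$, then $\delta\to 0$, and
finally $\eta\to 0$.
\epf

\section{The case of equality}

This section contains the proof of Theorem \ref{equal}. We need the following
fact, which is a consequence of the 2-dimensional case of the main theorem of
\cite{FLM}. Let $U_m$ be Lipschitz maps from a plane domain to $\R^2$, bounded
in $W^{1,1}$ and converging in $L^1$ to $U\in W^{1,2}$. Then
\begin{equation} \label{flm}
\int|\det dU|\leq\liminf\int|\det dU_m|~.
\end{equation}

\medskip

{\em Step 1: almost isometric maps.} By (\ref{ineq}), $S\equiv-n(n-1)$. Choose
sequences of parameters, in the order $\eta,\delta,\zeta_1,\zeta_2,\epsilon$,
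such that $\eta$, $\delta$ and all the error terms in the last proof tend to
$0$. We also require that $\epsilon\Lambda^2\leq 1$, and that the right-hand
side of (\ref{jac}) tends to $0$ for $\tau=1/2$. Call $F_m$ the resulting maps;
we omit the index on $J$, $\zeta$, $w$ and $\sigma_i$.

By (\ref{degree}), $\int\zeta^2J\to\vol(N)=\vol(M,g)$. By (\ref{excess}),
$\int\zeta^2(J-1)_+\to 0$. Hence $\zeta^2J\to 1$ in $L^1$, and $\zeta\to 1$,
$J\to 1$ in measure. Now (\ref{jac}) with $\tau=1/2$ gives
\begin{align*}
\int\zeta^2(J-\tfrac12)_+&\big(\cK-n(n-1)J^{2/n}\big)\\
&\leq\int(J-\tfrac12)_+\big(n(n-1)(1-J^{2/n})+2(1-1/w)\big)_++o(1)~.
\end{align*}
The last integrand is bounded and tends to $0$ in measure. By (\ref{amgm}) and
$|K_{ij}|\geq c$, we get $\sigma_i\sigma_j\to 1$ in measure for all $i\neq j$.
As $n\geq 3$,
\begin{equation} \label{measure}
\sigma_i\to 1\quad\mbox{in measure, for all } i~.
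\end{equation}

Let $E(G)=\int\|dG\|$, and let $E_0$ be its infimum over Lipschitz maps. For
small $\epsilon$ we have $\phi(t)\geq(1-\sqrt\epsilon)t-\sqrt\epsilon$. Moreover
$w\geq 1$, $w\to 1$ in $L^1$, and $\Lambda\to\infty$. So assertion 2 of
Proposition \ref{weight} implies $E(F_m)\to E_0$. The maps $F_m:M\to N$ are
thus bounded in $W^{1,1}$, and we may assume that they converge almost
everywhere to some $F:M\to N$. Applying (\ref{degree}) to $\xi\zeta_2^2$ and
passing to the limit shows that
\begin{equation} \label{push}
F_*dV_g=dV_h~.
\end{equation}

\smallskip

{\em Step 2: $F$ is in $W^{1,2}_{loc}(\Mo)$.} Let $\psi_t$ be the flow of a
vector field with compact support in $\Mo$. For linear maps $A$ and $L$, and
$T=(A^*A)^{1/2}$, the Cauchy--Schwarz inequality gives
$\|AL\|\leq\frac12(\tr T+\tr L^*TL)$, with equality when $L$ is the identity.
After a change of variables, it follows that
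$$ E(F_m\circ\psi_t)+E(F_m\circ\psi_{-t})\leq(2+Ct^2)E(F_m)~. $$
Both terms on the left are at least $E_0$, so
$E(F_m\circ\psi_t)\leq E_0+Ct^2+o(1)$ as $m\to\infty$.

Let $H$ be the midpoint of $F_m$ and $F_m\circ\psi_t$ for $h_j$, and let $\ell$
be their distance. Then $dH=L_0\,dF_m+L_1\,d(F_m\circ\psi_t)$. By comparison of
Jacobi fields, $L_0$ and $L_1$ have norm $1/2$ along the geodesic, and at most
$1/(2\cosh(\sqrt c\,\ell/2))$ orthogonally to it. Thus
$\|L_0\|\leq n/2-c'\min(\ell^2,1)$ for some $c'>0$, and
$$ \|dH\|\leq\min\Big(\tfrac12\|dF_m\|,\ \sigma_1\|L_0\|\Big)
+\tfrac12\|d(F_m\circ\psi_t)\|~. $$
As $j\to\infty$, the maps $H$ subconverge to a Lipschitz map, whose energy is at
least $E_0$. Using Lemma \ref{lsc}, and then (\ref{measure}) as $m\to\infty$, we
obtain
$$ \int\min\big(d_N(F,F\circ\psi_t)^2,1\big)\leq Ct^2~. $$
Since $N$ is compact, this proves the claim.

\smallskip

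{\em Step 3: $dF$ is an isometry almost everywhere.} By (\ref{phi}),
$$ (\sigma_1\sigma_2)^{3/2}\leq\sigma_1^2\sigma_2
\leq 2B(dF_m)+2\epsilon\Lambda^2~. $$
So, by assertion 4 of Proposition \ref{weight}, the functions
$\sigma_1\sigma_2{\bf 1}_{\Omega(F_m)}$ are equi-integrable.

Let $\xi=(\xi_1,\xi_2):N\to\R^2$ be smooth, with support disjoint from $\Sigma$,
and consider a coordinate box in $\Mo$. Apply (\ref{flm}) to $\xi\circ F_m$ on
the slices parallel to the first two coordinates. To have a $W^{1,1}$ bound on
almost every slice, we use Fatou's lemma for the sum of $|\det|$ and of a small
multiple of the norm of the differential, and then let this multiple tend to
$0$. With (\ref{measure}) and equi-integrability, the result is
$$ \int\big|F^*(d\xi_1\wedge d\xi_2)(\partial_1,\partial_2)\big|
\leq\int\big(|d\xi_1\wedge d\xi_2|\circ F\big)\,|\partial_1\wedge\partial_2|~.
$$
The box, the coordinates and $\xi$ are arbitrary, and $F\notin\Sigma$ almost
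everywhere by (\ref{push}). Hence the singular values of $dF$ satisfy
$\sigma_1\sigma_2\leq 1$ almost everywhere.

On the other hand, if $F$ is Lipschitz on a compact set $K$, then (\ref{push})
and the area formula give $\vol(K)\leq\vol(F(K))\leq\int_K|\det dF|$. Such sets
exhaust $M$ up to a null set, so $\sigma_1\cdots\sigma_n\geq 1$ almost
everywhere. As $n\geq 3$, the two inequalities force $\sigma_i=1$ for all $i$.

\smallskip

{\em Step 4: conclusion.} By Steps 2 and 3, $F$ is 1-Lipschitz. It is onto by
(\ref{push}). The volumes are equal, so by the area formula almost every point
of $N$ has exactly one preimage. The sign of $\det dF$ at this preimage is the
degree of $F$, so it is constant. Up to orientation, $F$ is therefore a map of
bounded distortion, and it is open by Reshetnyak's theorem \cite{Re}. An open
map for which almost every point has a single preimage is injective. Hence $F$
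is a quasiconformal homeomorphism. Its inverse is a Sobolev map whose
differential is an isometry, so it is 1-Lipschitz as well. This proves Theorem
\ref{equal}.
\epf

\section{Applications to rigidity}

\begin{thm} \label{rigid}
Let $g$ and $h$ be negatively curved Einstein cone metrics on $(M,\Sigma)$, with
the same scalar curvature and the same cone angles, all at most $\pi$. Then
$(M,g)$ and $(M,h)$ are isometric.
\end{thm}

\pf
Rescale so that the scalar curvature is $-n(n-1)$. Theorem \ref{main}, applied
in both directions, shows that the volumes are equal. Now use Theorem
\ref{equal}.
\epf

The metrics need not be close to each other, nor hyperbolic. For $n=3$ this is a
proof of Kojima's theorem which does not deform the structures.

In dimension 4 the curvature assumption on one of the metrics can be dropped.
The next statement is due to \cite{BCG} and \cite{Le1} when $\Sigma$ is empty.
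Related estimates for angles $2\pi/m$, with $m$ an integer, are in \cite{Le2}.
We assume here that the cone metrics are also edge-cone metrics in the sense of
\cite{AL}.

\begin{cor}
Let $n=4$, and let $h$ be a real or complex hyperbolic cone metric on
$(M,\Sigma)$ with angles at most $\pi$. Every Einstein cone metric $g$ on
$(M,\Sigma)$ with the same angles is isometric to a multiple of $h$.
\end{cor}

\pf
By (\ref{ineq}), the scalar curvature of $g$ is negative. Normalize both metrics
so that $S=-12$, and orient $M$ so that $W_-(h)=0$. By the Gauss--Bonnet and
signature formulas of \cite{AL}, the integral of $S^2/24+2|W_-|^2$ for an
Einstein edge-cone metric depends only on $(M,\Sigma)$ and on the angles. Hence
$\vol(M,g)\leq\vol(M,h)$, and Theorems \ref{main} and \ref{equal} apply.
\epf

The argument also works when the target is only a representation. Let
$\rho:\pi_1(\Mo)\to\operatorname{Isom}^+(H^n)$ send each meridian to a
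nontrivial rotation about a subspace of codimension 2. These subspaces form a
bundle with contractible fibers over $\Sigma$. Extending a section of it gives a
Lipschitz $\rho$-equivariant map to $H^n$. By Stokes' theorem, the integral of
the Jacobian is the same for all such maps; call it $\vol(\rho)$. The following
is an analogue for cone-manifolds of the classical volume inequality for
representations (see \cite{Du}).

\begin{thm} \label{reps}
Let $g$ be a cone metric with angles $\alpha_i\leq\pi$. Suppose that $\rho$
sends the meridian of $\Sigma_i$ to a rotation whose angle is in
$[\alpha_i,2\pi-\alpha_i]$. Then
$$ |\vol(\rho)|\leq\int_M\left(\frac{S_-}{n(n-1)}\right)^{n/2}dV_g~. $$
In particular, the holonomy of a hyperbolic cone-manifold with angles at most
$\pi$ has maximal volume among the representations with the same rotation
angles.
\end{thm}

\pf
If $\rho$ fixes a point at infinity, the volume form of $H^n$ has a bounded
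invariant primitive, and $\vol(\rho)=0$. Otherwise, follow Sections 2 to 4 with
$X=H^n$, $h_j=h$, $\Omega(F)=\Mo$ and $\zeta_2=1$. A fixed Lipschitz equivariant
map replaces the identity, and the definition of $\vol(\rho)$ replaces
(\ref{degree}). The compactness in $\cF$ used only the absence of a fixed point
at infinity. In Lemma \ref{poincare}, $\Theta$ is now congruent to the rotation
angle modulo $2\pi$, so we still have $|\Theta|\geq\alpha$. This bounds
$\vol(\rho)$, and reversing the orientation of $H^n$ bounds $-\vol(\rho)$.
\epf

The bound $\pi$ is optimal in the last assertion of Theorem \ref{reps}.

\begin{ex}
Let $\Sigma$ be a sufficiently short geodesic in a closed hyperbolic 3-manifold.
By \cite{HK2}, there is a family of hyperbolic cone metrics on $(M,\Sigma)$ with
all angles in $(0,2\pi]$. If $\pi<\alpha<2\pi$, the metrics of angles $\alpha$
and $2\pi-\alpha$ have conjugate holonomies along the meridian. By
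(\ref{schlafli}), the second has strictly larger volume.
\end{ex}

We do not know whether Theorems \ref{main} and \ref{rigid} hold for angles up to
$2\pi$. The proof given here stops at $\pi$: for larger $\alpha$, inequality
(\ref{wirt}) fails for curves through the apex, and the maps of Section 2 need
not be Lipschitz. The same threshold is known for harmonic and minimal maps
between cone surfaces \cite{Ge,To}.

\end{document}
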